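\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\jp}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Permanent capture of solitons for the cubic Klein-Gordon equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study slow collisions of ground states of the focusing cubic Klein-Gordon equation in $\R^{1+3}$ and show that they can end in permanent capture. For every $N\ge2$ and every small speed, we construct a solution which is a pure $N$-soliton of that speed as $t\to-\infty$, and whose solitons then revolve around each other forever. They form a regular polygon of side at most $2\log\log t+C$. The proof combines an approximate invariant manifold, which is accurate beyond all orders along circular orbits, a pointwise bound for radiation emitted in the distant past, and a topological argument.
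\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the collision of solitons for the equation
\begin{equation}\label{NLKG}\tag{NLKG}
\partial_t^2u-\Delta u+u-u^3=0,\qquad u(t,x)\in\R,\quad (t,x)\in\R\times\R^3 .
\end{equation}
It is locally well posed in $H^1\times L^2$, and its flow conserves
\[
E(u,\partial_tu)=\int \frac12\big(|\partial_tu|^2+|\nabla u|^2+u^2\big)-\frac14u^4 .
\]
Let $Q$ be the ground state, the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ (see \cite{Kw}). For $|v|<1$ set
\[
Q_v(x)=Q\Big(x+\big((1-|v|^2)^{-1/2}-1\big)\frac{v\cdot x}{|v|^2}\,v\Big).
\]
The solution $Q_v(x-x_0-vt)$ is a \emph{soliton} of velocity $v$.

C\^ote and Mu\~noz \cite{CMu} proved that any finite family of solitons with distinct velocities is the asymptotic state, in one time direction, of a solution of \eqref{NLKG}. These \emph{pure multi-solitons} were classified by Chen and Jendrej \cite{CJ}. The collision problem asks what becomes of them in the other time direction. For non-integrable equations it has been solved in a few regimes, notably by Martel and Merle for the quartic KdV equation \cite{MM1,MM2} and by Moutinho for slow $\phi^6$ kinks \cite{Mo}. In those results the solitons separate again, with almost their initial speeds.

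Solitons with the same asymptotic velocity have also been studied. Aryan \cite{Ar} constructed a two-soliton of \eqref{NLKG} with distance $\sim2\log t$, following work of Martel and Rapha\"el \cite{MR} and Nguyen \cite{Ng} on Schr\"odinger equations. He noted that no other rate seems possible for such strongly interacting pure solutions. Rigidity theorems of this type hold for generalized KdV equations \cite{Je} and for the damped Klein-Gordon equation \cite{CMYZ}.

On the other hand, two solitons of the same sign attract each other, so in dimension at least two they could orbit. Spiraling pairs and rotating rings of solitons are well documented in optics, over finite propagation distances \cite{SS,DK}. An orbiting soliton is accelerated and is expected to radiate. This raises two questions. Can an orbital motion survive for all time? Can it result from the collision of free solitons? We answer both positively.

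Let $O_\theta$ be the rotation of angle $\theta$ about the $x_3$-axis, and identify $\R^2$ with $\R^2\times\{0\}$. The integer $N\ge2$ is fixed. For $z\in\R^2$ we write $z_j=O_{2\pi j/N}\,z$, $0\le j<N$, and similarly for other vectors.

\begin{thm}\label{main}
Let $N\ge2$. There are $\beta_0,C>0$ such that the following holds for every $\beta\in(0,\beta_0)$. There exist a global solution $(u,\partial_tu)\in C(\R,H^1\times L^2)$ of \eqref{NLKG}, vectors $z^\infty,v^\infty\in\R^2$ with $|v^\infty|=\beta$, and a $C^1$ curve $z(t)=\rho(t)(\cos\theta(t),\sin\theta(t))$, $t\ge0$, with these properties.
\begin{enumerate}
\item[(i)] As $t\to-\infty$, exponentially fast,
\[
\Big\|(u,\partial_tu)(t)-\sum_j\big(Q_{v_j^\infty},-v_j^\infty\cdot\nabla Q_{v_j^\infty}\big)(\cdot-z_j^\infty-tv_j^\infty)\Big\|_{H^1\times L^2}\to0 .
\]
\item[(ii)] For all $t\ge0$,
\[
\Big\|u(t)-\sum_jQ(\cdot-z_j(t))\Big\|_{H^1}+\|\partial_tu(t)\|_{L^2}\le C\beta .
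\]
\item[(iii)] The distance $\ell(t)=2\rho(t)\sin(\pi/N)$ between neighbouring solitons is at least $2\log(1/\beta)-C$ for all $t\ge0$. For all large $t$,
\[
\ell(t)\le2\log\log t+C,\qquad \theta'(t)\ge\frac1{C\log t\,\log\log t}.
\]
\end{enumerate}
\end{thm}

Thus $N$ solitons with distinct velocities come in, and all of them leave the collision with asymptotic velocity $\lim z_j(t)/t=0$. They make infinitely many turns, so their relative directions have no limit. To our knowledge this is the first rigorous example of permanent capture for \eqref{NLKG}. It also shows that the rate $\log t$ is not universal once a small amount of radiation is allowed.

We point out two limits of the statement. The solutions are exceptional: the impact parameter and the unstable mode of $Q$ are tuned. Also, we do not prove that $\ell(t)\to\infty$. That would require a lower bound on the radiation, and our argument is designed to work without one.

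We now outline the proof. To leading order the centres obey Newton's law with an exponentially decaying attractive force. Its circular orbits are hyperbolic, and their stable manifolds come from infinity. We aim the solitons along such a manifold. To follow it we build an approximate invariant manifold to high order, in the spirit of \cite{KMR,Mac}. We then correct it so that, on a circular orbit of side $\ell$, the error is $\exp(-ce^{\ell/2})$. This is the origin of the double logarithm.

The main difficulty is the radiation. The ring may stay near one radius for an arbitrarily long time. The dispersive estimate only shows that the waves emitted during that time have size $S^{-1/2}$ at a time $S$ later. The torque they exert is quadratic, and $S^{-1}$ just fails to be integrable. In Lemma \ref{old} we combine the explicit propagator with the finiteness of the energy to obtain $S^{-3/5}$. Two unstable directions remain. We control them by a topological argument and then pass to a limit, as in \cite{CMM,CMu}.

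\subsection*{Organization of this paper}
Section \ref{s2} contains the linear estimates. In Section \ref{s3} we construct the approximate solutions and study the motion of their centres. Section \ref{s4} gives exact solutions on large finite time intervals, and Section \ref{s5} completes the proof of Theorem \ref{main}.

\section{Linear theory}\label{s2}

We write $\jp{\cdot,\cdot}$ for the $L^2$ product, $D=x_1\partial_2-x_2\partial_1$ and $z^\perp=O_{\pi/2}z$. A function is \emph{symmetric} if it is invariant under $O_{2\pi/N}$ and under $x_3\mapsto-x_3$. For a radius $\rho$ we put
\[
\ell(\rho)=2\rho\sin(\pi/N),\qquad \e(\rho)=e^{-\ell(\rho)/2}.
\]
The notation $O^*(X)$ means $O(\rho^CX)$ for some $C$.

\subsection{The linearized operators}

We recall that $Q$ has radial derivatives $Q^{(k)}(r)\sim(-1)^kc_Qe^{-r}/r$ as $r\to\infty$, with $c_Q>0$. Let $L=-\Delta+1-3Q^2$.

\begin{lem}\label{spec}
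The operator $L$ has a single negative eigenvalue $-e_0^2$, which is simple. Its eigenfunction $Y$ is radial and is $O(e^{-|x|})$ with all its derivatives. The kernel of $L$ is spanned by $\partial_1Q,\partial_2Q,\partial_3Q$. There is no other eigenvalue, and $1$ is not a resonance. If $P_c$ is the orthogonal projection onto $\{Y,\nabla Q\}^\perp$, then
\begin{equation}\label{KK}
\Big\|\jp x^{-3}\frac{\sin(t\sqrt L)}{\sqrt L}P_ch\Big\|_{H^1}\lesssim\jp t^{-3/2}\|\jp x^3h\|_{L^2}.
\end{equation}
\end{lem}

The description of the nonpositive spectrum and the absence of embedded eigenvalues are classical; see \cite{Kw,We,NS}. Costin, Huang and Schlag \cite{CHS} proved that in the radial sector there is no eigenvalue in $(0,1]$ and no resonance. Li and Yang \cite{LY} excluded eigenvalues in $(0,1]$ without symmetry. Resonances can only occur in the radial sector. Estimate \eqref{KK} is then the theorem of Komech and Kopylova \cite{KK}, valid for potentials that are $O(\jp x^{-3-})$ with their gradient and have a regular threshold.

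For $z\in\R^2$ large, define
\begin{gather*}
R_z=\sum_jQ(\cdot-z_j),\qquad \Phi=\partial_zR_z=(\Phi_1,\Phi_2),\qquad L_z=-\Delta+1-3R_z^2,\\
d(x)=\min_j|x-z_j|,\qquad \|h\|_{l,\nu}=\sum_{|\alpha|\le l}\|e^{\nu d}\partial^\alpha h\|_{L^2}.
\end{gather*}
With $\mu=N\|\partial_1Q\|_{L^2}^2$ and $\e=\e(|z|)$, we have
\[
\jp{\Phi_i,\Phi_k}=\mu\delta_{ik}+O^*(\e^2),\qquad \|L_z\Phi\|_{L^2}=O^*(\e^2),\qquad DR_z=-z^\perp\cdot\Phi .
\]

\begin{lem}\label{ell}
For $|z|$ large and $h\in L^2$ symmetric, there are a unique symmetric $\varphi\in H^2$ and a unique $g\in\R^2$ such that
\[
L_z\varphi+g\cdot\Phi=h,\qquad \jp{\varphi,\Phi}=0 .
\]
Moreover $\|\varphi\|_{l+2,\nu}+|g|\lesssim\|h\|_{l,\nu}$ for $l\ge0$ and $0\le\nu\le3/4$.
\end{lem}

\begin{proof}
Suppose the estimate fails for $l=\nu=0$. Then along some sequence $|z|\to\infty$, $\|\varphi\|_{H^2}+|g|=1$ and $h\to0$. Pairing with $\Phi$ gives $g\to0$. A weak limit of $\varphi(\cdot+z)$ lies in $\ker L$, is even in $x_3$, and is orthogonal to $\partial_1Q$ and $\partial_2Q$. So it vanishes. Hence $R_z^2\varphi\to0$ in $L^2$ and $\varphi\to0$ in $H^2$, a contradiction.

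Existence follows from the Fredholm alternative. The other estimates follow by induction on $l$ from $\varphi=(1-\Delta)^{-1}(3R_z^2\varphi-g\cdot\Phi+h)$, since $R_z^2\lesssim e^{-2d}$ and $d$ is $1$-Lipschitz.
\end{proof}

\subsection{Pointwise bounds for the free flow}

The operator $G(t)=\sin(t\sqrt{1-\Delta})/\sqrt{1-\Delta}$, $t>0$, is the convolution with
\begin{equation}\label{ker}
\frac{\delta(t-|x|)}{4\pi t}-\mathbf 1_{|x|<t}\,\frac{J_1(\varrho)}{4\pi\varrho},\qquad \varrho=\sqrt{t^2-|x|^2},
\end{equation}
where the Bessel function satisfies $|J_1|+|J_1'|\lesssim\jp\varrho^{-1/2}$. We write $\G\N(t)=\int_{-\infty}^tG(t-s)\N(s)\,ds$. By \eqref{ker} and the trace inequality $\|h\|_{L^2(|x-x_0|=t)}\lesssim\|h\|_{H^1}$,
\begin{equation}\label{short}
\|G(t)h\|_{L^\infty}\le C_M\min\big(\|h\|_{L^\infty},\|h\|_{H^1}\big),\qquad 0<t\le M.
\end{equation}
For long times we use fluxes, an idea that goes back to Morawetz and Strauss \cite{MS}. For $n\ge0$ on $\R^{1+3}$, let
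\[
[n]=\sup\Big\{\int n(\phi(y),y)\,dy\ :\ \phi\text{ is $1$-Lipschitz}\Big\}.
\]

\begin{lem}\label{flux}
Let $\gamma<1/2$, $M\ge1$ and $(t,x)\in\R^{1+3}$. Assume that $|\N(s,y)|\le(t-s)^\gamma n(s,y)$ whenever $t-s\ge\max(M,|x-y|)$. Then
\[
|\G(\mathbf 1_{s\le t-M}\N)(t,x)|\lesssim M^{\gamma-1/2}[n].
\]
\end{lem}

\begin{proof}
For fixed $y$, use $\varrho$ as a variable in place of $s$, so that $t-s=\sqrt{\varrho^2+|x-y|^2}$. Then
\[
\G\N(t,x)=\frac1{4\pi}\int_{[0,\infty)}\Big(\int\frac{\N(s,y)}{t-s}\,dy\Big)\big(\delta_0(d\varrho)-J_1(\varrho)\,d\varrho\big).
\]
For fixed $\varrho$, $s$ is a $1$-Lipschitz function of $y$. After truncation to $t-s\ge M$, the inner integral is at most $\max(M,\varrho)^{\gamma-1}[n]$. It remains to integrate in $\varrho$.
\end{proof}

The next lemma gains a power over the rate $S^{-1/2}$.

\begin{lem}[Old radiation]\label{old}
Let $w=\G\N$, where $\N$ vanishes for very negative times. Assume that $|\N(s,y)|\le\jp y^{-1/4}n(s,y)$ with $[n]\lesssim1$, and that $\|w(t_0)\|_{L^2}+\|\partial_tw(t_0)\|_{L^2}\lesssim1$. If $S=t-t_0$ is large, then $H=\G(\mathbf 1_{s\le t_0}\N)$ satisfies
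\[
|H(t,x)|\lesssim S^{-3/5}\jp x^{1/4}.
\]
\end{lem}

\begin{proof}
Lemma \ref{flux} gives $|H(t,x)|\lesssim S^{-1/2}$, which suffices if $|x|\ge S^{2/5}$. Let $|x|\le S^{2/5}$. The region $|y|>(t-s)^{2/5}$ contributes $O(S^{-3/5})$, by Lemma \ref{flux} with $\gamma=-1/10$.

In the remaining region the singular part of \eqref{ker} is absent and $|\varrho-(t-s)|\lesssim(t-s)^{-1/5}$. So we may replace $\varrho$ by $t-s$ in the kernel, with an error $O((t-s)^{-17/10})$. Since $\|\N(s)\|_{L^1}\le[n]$, the total error is $O(S^{-7/10})$. The new kernel does not depend on $x$. Therefore
\[
H(t,x)=c(t)+O(S^{-3/5})\qquad\text{for }|x|\le S^{2/5}.
\]
Now $H$ is the free evolution of $(w,\partial_tw)(t_0)$, so $\|H(t)\|_{L^2}\lesssim1$. The ball has volume $\approx S^{6/5}$, and this forces $|c(t)|\lesssim S^{-3/5}$.
\end{proof}

\section{Construction of approximate $N$-solitons}\label{s3}

\subsection{An almost invariant manifold}

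Let $I(|y|)=\int Q^3(x)Q(x-y)\,dx$. By dominated convergence, $I^{(k)}(r)\sim(-1)^kc\,e^{-r}/r$ with $c>0$. Expanding the energy and using the equation of $Q$ gives
\begin{equation}\label{ER}
E(R_z,0)=NE(Q,0)-\sum_{j<k}I(|z_j-z_k|)+O(\e^3),
\end{equation}
and this expansion can be differentiated in $z$. With $\rho=|z|$, define the force
\[
f(\rho)=-\frac1\mu\frac d{d\rho}\sum_{j<k}I(|z_j-z_k|).
\]
Nearest neighbours dominate. Hence, for some $c_*>0$,
\begin{equation}\label{f}
\rho f=(c_*+o(1))\e^2,\qquad f'=-\big(2\sin(\pi/N)+o(1)\big)f,\qquad f''=O(f).
\end{equation}

We consider smooth families $h(z,v)$ of symmetric functions, for $|z|$ large and $v\in\R^2$, $|v|\le1/2$. Let $\delta=(|v|^2+\e^2)^{1/2}$. We say that $h\in T^k$ if
\[
\|\partial_z^\alpha\partial_v^{\alpha'}h\|_{l,\nu}\lesssim\delta^{k-|\alpha'|}\qquad\text{for all }\alpha,\alpha',l\text{ and }\nu<1/2.
\]
We say that $h\in S^k$ if the same bounds hold with the additional factor $\e/\delta$. We use the same notation for vector valued functions of $(z,v)$. Then $S^k\subset T^k$ and $T^k\cdot S^l\subset S^{k+l}$. If $F\in S^2$, the vector field
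\[
X=v\cdot\partial_z+F\cdot\partial_v
\]
maps $T^k$ to $T^{k+1}$ and $S^k$ to $S^{k+1}$. Let $B(z,v)=\sum_jQ_{v_j}(\cdot-z_j)$, and note that $B-R_z\in T^2$.

\begin{prop}\label{slow}
Let $A\ge3$. There exist $\U(z,v)$ and $F(z,v)$, equivariant under the rotations $O_\theta$, and a smooth function $\Omega(\rho)>0$, with the following properties. Set
\[
\E=X^2\U-\Delta\U+\U-\U^3 .
\]
\begin{enumerate}
\item[(i)] $\U-B\in S^2$, $\ F+f(|z|)z/|z|\in S^3$, and $\E\in S^A$.
\item[(ii)] $\Omega^2=f/\rho+O^*(\e^3)$, and this can be differentiated. If $v=\Omega(|z|)z^\perp$, then
\[
F=-\Omega^2z,\qquad |\E|+|\nabla\E|\lesssim e^{-1/(10\e)}e^{-d/4}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. Expansion to high order.} In this step all estimates hold for $\nu\le3/4$.

Suppose $\U-B\in S^2$ and $F\in S^2$. Replace $(\U,F)$ by $(\U+\varphi,F+g)$, where $\varphi,g\in S^k$ and $k\ge2$. Let $\tilde X$ and $\tilde\E$ be the new vector field and the new error. We have
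\begin{gather*}
\tilde X^2(\U+\varphi)=X^2\U+g\cdot\partial_v(X\U)+\tilde X(g\cdot\partial_v\U)+\tilde X^2\varphi,\\
\partial_v(X\U)=\partial_z\U+X\partial_v\U+\partial_vF\cdot\partial_v\U .
\end{gather*}
Since $\U-R_z\in T^2$, it follows that
\begin{equation}\label{Tfacts}
\partial_v\U\in T^1,\qquad \partial_v(X\U)-\Phi\in T^2,
\end{equation}
and therefore
\begin{equation}\label{gain}
\tilde\E-\E-L_z\varphi-g\cdot\Phi\in S^{k+2}.
\end{equation}

Start from $\U=B$, $F=0$. Each soliton is an exact solution, so $\E=\sum_jQ_{v_j}^3(\cdot-z_j)-B^3\in S^2$. Whenever $\E\in S^k$, solve $L_z\varphi+g\cdot\Phi=-\E$ by Lemma \ref{ell}. Differentiating this equation in $(z,v)$ shows that $\varphi,g\in S^k$. By \eqref{gain}, $\tilde\E\in S^{k+2}$. After finitely many steps, $\E\in S^{A+2}$.

For the first correction, pair the equation with $\Phi$. Modulo $S^3$ we get
\[
\mu g=\Big\langle R_z^3-\sum_jQ^3(\cdot-z_j),\Phi\Big\rangle=-\partial_zE(R_z,0)=-\mu f\,z/|z|,
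\]
by \eqref{ER}. The later corrections are in $S^4$. This gives (i). By uniqueness in Lemma \ref{ell}, $\U$ and $F$ are equivariant under $O(2)$ and even in $v$.

\smallskip
\textbf{Step 2. Circular orbits.} Let $z=\rho e_1$ and $v=\rho\omega e_2$. By the symmetries, $F$ is parallel to $e_1$ and $\U$ is even in $x_2$. By (i), the equation $F=-\omega^2z$ has a solution $\omega=\tilde\Omega(\rho)$ with $\tilde\Omega^2=f/\rho+O^*(\e^3)$. At this point $X^2\U=\tilde\Omega^2D^2\U$, by equivariance. Hence $\tilde U=\U(\rho e_1,\rho\tilde\Omega e_2)$ satisfies
\[
\tilde\Omega^2D^2\tilde U-\Delta\tilde U+\tilde U-\tilde U^3=O^*(\e^{A+2})
\]
in every norm $\|\cdot\|_{l,3/4}$.

Let $\chi$ be a smooth radial cut-off, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. We look for $U=\tilde U+\varphi$ and $\Omega^2=\tilde\Omega^2+s$, with $\varphi$ symmetric, even in $x_2$ and orthogonal to $\Phi_1$, such that
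\begin{equation}\label{cut}
\Omega^2\chi(\e x)D^2U-\Delta U+U-U^3=0 .
\end{equation}
We use the weight $\nu=1/2$. The error at $(\varphi,s)=0$ is $O^*(\e^{A+2})$.

The main linear part is $(\varphi,s)\mapsto L_z\varphi+sD^2R_z$. We have $\|D^2R_z\|_{0,1/2}\lesssim\rho^2$ and
\[
\jp{D^2R_z,\Phi_1}=-\tfrac12\partial_\rho\|DR_z\|_{L^2}^2=-\mu\rho+o(1).
\]
So Lemma \ref{ell} applied to $h=D^2R_z$ gives a pair $(\varphi_*,g_*e_1)$ with $g_*\sim-\rho$ and $\|\varphi_*\|_{2,1/2}\lesssim\rho^2$. Subtracting a multiple of this pair, we solve $L_z\varphi+sD^2R_z=h$ uniquely, with
\[
\|\varphi\|_{2,1/2}+\rho^2|s|\lesssim\rho\|h\|_{0,1/2}.
\]
The operator $\tilde\Omega^2\chi(\e x)D^2$ has norm $O(\tilde\Omega^2\e^{-2})=O(\rho^{-2})$ from $\|\cdot\|_{2,1/2}$ to $\|\cdot\|_{0,1/2}$. The other linear terms have norm $O^*(\e^2)$, and the nonlinear terms are at least quadratic with coefficients $O^*(\e^{-2})$. The contraction principle gives a solution $(\varphi,s)=O^*(\e^{A+2})$. The equation is uniformly elliptic, so the same bound holds for all derivatives in $x$. Differentiating \eqref{cut} gives it for all derivatives in $\rho$.

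Finally, add to $\U$ the equivariant function of $z$ alone which equals $U-\U(\rho e_1,\rho\Omega e_2)$ at $z=\rho e_1$. Add to $F$ the radial field, depending on $z$ alone, which makes $F(z,\Omega z^\perp)=-\Omega^2z$. Both corrections are in $S^{A+1}$, so (i) persists by \eqref{gain}. At $(\rho e_1,\rho\Omega e_2)$, \eqref{cut} now gives $\E=\Omega^2(1-\chi(\e x))D^2U$. On the support of this function $d\ge1/(2\e)$, and (ii) follows.
\end{proof}

\subsection{The reduced flow}

We now study the system
\begin{equation}\label{red}
z'=v,\qquad v'=F(z,v).
\end{equation}
Let $(\rho,\theta)$ be the polar coordinates of $z$, and let $q=v\cdot z/\rho$ and $\omega=v\cdot z^\perp/\rho^2$. Put $\lambda=\sqrt{-f'}$. By \eqref{f},
\[
\rho\Omega=(\sqrt{c_*}+o(1))\e,\qquad \lambda\approx\e\rho^{-1/2}.
\]
Define the angular momentum
\[
\J(z,v)=-\jp{X\U,D\U},\qquad J(\rho)=\J\big(\rho e_1,\rho\Omega(\rho)e_2\big).
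\]
Along \eqref{red} we have $\J'=-\jp{\E,D\U}$. Moreover $X\U-v\cdot\Phi\in T^3$. So for $|v|=O^*(\e)$,
\begin{equation}\label{Jexp}
\J=\mu\rho^2\omega+O^*(\e^3),
\end{equation}
and we may apply $\partial_z$ and $\e\partial_v$ to this expansion. In particular $J$ decreases to $0$ and $-J'\approx\rho\e$.

\begin{lem}\label{lin}
Let $\sigma$ be large, and evaluate $\e,\lambda,\Omega$ at $\sigma$. Let $y=\rho-\sigma$ and $\zeta=\J(z,v)-J(\sigma)$. If $|y|\le1$ and $|q|+|\omega-\Omega|\le10\lambda$, then as $\sigma\to\infty$,
\begin{gather*}
\omega-\Omega=o(\lambda|y|+|q|)+O(\zeta),\\
\rho\omega^2+F\cdot z/\rho=\lambda^2y\,(1+O(y))+o(\lambda^2|y|+\lambda|q|)+O(\zeta).
\end{gather*}
\end{lem}

\begin{proof}
Compare with the circular state $(\rho,q,\omega)=(\sigma,0,\Omega)$. By \eqref{Jexp} and the mean value theorem,
\[
\omega=\Omega\sigma^2/\rho^2+O^*(\e^3|y|+\e^2|q|)+O(\zeta).
\]
This gives the first claim. The expression $\rho\omega^2+F\cdot z/\rho$ vanishes at the circular state. By Proposition \ref{slow}(i), it therefore equals
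\[
\sigma\Omega^2(\sigma^3/\rho^3-1)+f(\sigma)-f(\rho)+O^*(\e^3|y|+\e^2|q|)+O(\zeta).
\]
We conclude by \eqref{f} and $\Omega^2=o(\lambda^2)$.
\end{proof}

The left side of the second identity is $q'$ along \eqref{red}. So circular orbits are hyperbolic, and we next follow their stable direction backward in time.

Let $A\ge1000$ and let $\sigma_0$ be large depending on $A$. Denote by $\e_0,\lambda_0,\Omega_0$ the values at $\sigma_0$, and set
\[
p=11/20,\qquad T_0=\e_0^{-1000},\qquad \eta_0=T_0^{-p}.
\]
For $s_1\in[-2,2]$, let $(\bar z,\bar v)$ be the solution of \eqref{red} such that, at $t=0$,
\begin{equation}\label{refdata}
\theta=0,\quad \rho-\sigma_0+\frac q{\lambda_0}=s_1\eta_0,\quad \rho-\sigma_0-\frac q{\lambda_0}=4\eta_0,\quad \J=J(\sigma_0).
\end{equation}
By \eqref{Jexp}, the last condition determines $\omega$ near $\Omega_0$.

\begin{lem}\label{ref}
This solution exists for all $t\le0$ and satisfies
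\begin{gather*}
|\bar z|\ge\sigma_0,\qquad |\bar v|=(1+o(1))\sigma_0\Omega_0,\qquad |\J(\bar z,\bar v)-J(\sigma_0)|\le\e_0^{900},\\
\e(|\bar z(t)|)\le\e_0\min\big(1,e^{c\e_0(t+t_1)}\big),\qquad t_1=C\sigma_0/\lambda_0,
\end{gather*}
where $c,C>0$ do not depend on $A$. As $t\to-\infty$, $\bar z-z^\infty-tv^\infty$ and $\bar v-v^\infty$ tend to $0$ exponentially, for some $z^\infty,v^\infty$ that depend continuously on $(\sigma_0,s_1)$.
\end{lem}

\begin{proof}
Let $y=\rho-\sigma_0$ and $r=-q/(\lambda_0y)$. At $t=0$ we have $y\ge\eta_0$ and $r\in[1/3,3]$. Fix a small constant $c_1$. As long as $y\le c_1$, $r\in[1/4,4]$ and $|t|\le\e_0^{-2}$, we have $\zeta=O^*(\e_0^{A-2})=o(\lambda_0^2\eta_0)$. So Lemma \ref{lin} gives
\[
-y'=\lambda_0ry,\qquad -r'=\lambda_0\big(1-r^2+O(c_1)+o(1)\big).
\]
Hence $r$ stays in $[1/4,4]$ backward in time, and $y$ reaches $c_1$ after a time $O(\lambda_0^{-1}\log(1/\eta_0))=O(\sigma_0/\lambda_0)$. Up to that time $|v|=(1+o(1))\sigma_0\Omega_0$ and, by \eqref{Jexp}, $\rho^2\omega=(1+o(1))\sigma_0^2\Omega_0$.

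For earlier times we use a continuity argument. Assume that these last two estimates hold with small relative errors and that $q\le-c_1\lambda_0/8$. The remainder in $F=-fz/\rho+S^3$ is $O(\e_0^2\e(\rho))$. For $\rho\ge\sigma_0+c_1$ we have $\rho^3f(\rho)\le(1-c)\sigma_0^3f(\sigma_0)$, so the centrifugal term $\rho\omega^2$ dominates and $q'>0$. Thus $q\le-c_1\lambda_0/4$ at all earlier times.

Integrating the remainder, we find that $\rho^2\omega$ varies by $O^*(\e_0^2)$, and that $\frac12|v|^2-\int_\rho^\infty f$ varies by $O^*(\e_0^3)$. Since $\int_\rho^\infty f=o(\e_0^2)$, the argument closes.

The radius reaches $2\sigma_0$ after a time $O(\sigma_0/\lambda_0)$. Beyond that point $q^2=|v|^2-\rho^2\omega^2\gtrsim\e_0^2$, which gives the bound on $\e(|\bar z|)$. The remaining claims follow by integrating $\J'=-\jp{\E,D\U}$ and $v'=F$.
\end{proof}

We now fix the constants. By \eqref{f} and Proposition \ref{slow}(i), there is $C_1$, independent of $A$, such that $\kappa=C_1\lambda_0$ satisfies
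\begin{equation}\label{kappa}
\lambda_0+\lambda_0^{-1}|\partial_zF|+|\partial_vF|\le\kappa/2\qquad\text{for }|z|\ge\sigma_0-1,\ |v|\lesssim\e_0 .
\end{equation}
We have $\kappa=o(\e_0)$, and $e^{\kappa t_1}\le\e_0^{-C_2}$ with $C_2$ independent of $A$. We take $A=1000+\lceil C_2\rceil$.

\section{Solutions on finite time intervals}\label{s4}

\subsection{The topological argument}

Given a small $\beta$, choose $\sigma_*$ such that $\sigma_*\Omega(\sigma_*)=\beta$. Our parameters are
\[
(\sigma_0,s_1,s_2)\in\mathcal P=[\sigma_*-1,\sigma_*+1]\times[-2,2]^2 .
\]
From now on $o(1)$ refers to $\beta\to0$ and is uniform in time, in the parameters, and in the number $T\ge1$ below.

Given a symmetric solution $u$ and a point $(z,v)$, put $V=\U(z,v)$, $w=u-V$ and $\Psi=\sum_jY(\cdot-z_j)$. For $\Theta\in\{\Phi_1,\Phi_2,\Psi\}$ let
\[
\Pi[\Theta]=\jp{\partial_tu-X\U,\Theta}-\jp{w,v\cdot\partial_z\Theta},
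\]
and define
\[
a=\mu^{-1}\jp{w,\Phi},\qquad \tilde a=\mu^{-1}\Pi[\Phi],\qquad b_\pm=\jp{w,\Psi}\pm e_0^{-1}\Pi[\Psi].
\]

Let $u$ be the solution of \eqref{NLKG} with data, at time $-T$,
\[
u=\U(\bar z,\bar v),\qquad \partial_tu=X\U(\bar z,\bar v)+s\hat\Psi .
\]
Here $\hat\Psi$ is the orthogonal projection of $\Psi$ onto $\{\Phi_1,\Phi_2\}^\perp$, and $s$ is chosen so that
\[
b_+(-T)=-b_-(-T)=s_2\,\e_0^{41/4}\eta_0e^{-\kappa T}.
\]
The solution is symmetric and smooth. It is a Schwartz function of $x$, and it exists as long as it is bounded.

We do not impose orthogonality conditions, because they would produce second derivatives of the parameters that are awkward to control. Instead we let $(z,v)$ solve
\begin{equation}\label{fb}
z'=v,\qquad v'=F(z,v)+m,\qquad m=a+2\tilde a,\qquad (z,v)(-T)=(\bar z,\bar v)(-T).
\end{equation}
Note that $a=\tilde a=0$ at time $-T$.

Define the local angular momentum $\Lambda$ and the associated radius $\sigma$ by
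\[
\Lambda(t)=-\jp{\partial_tu,DV}+\jp{w,D\partial_tV},\qquad J(\sigma(t))=\Lambda(t).
\]
In the rest of the paper $\e,\lambda,\Omega$ are evaluated at $\sigma(t)$, unless an argument is displayed. Set
\begin{gather*}
\tau=e^{1/(20\e)},\qquad \eta=\big((T_0+\max(t,0))^{-p}+\tau^{-p}\big)e^{\kappa\min(t,0)},\qquad W=\e^{10}\eta,\\
y_\pm=\rho-\sigma\pm q/\lambda .
\end{gather*}

\begin{defi}
The solution is \emph{trapped} on $[-T,t^*]$ if, on this interval,
\begin{gather}
|w|\le W\jp d^{1/4},\qquad |w|\le\sigma_0^{-1}\jp x^{-1/4},\label{B1}\\
|a|+|\tilde a|\le\e^{1/4}W,\qquad |b_\pm|\le3\e^{1/4}W,\label{B2}
\end{gather}
and in addition
\begin{alignat}{2}
&|\sigma-\sigma_0|\le1,\quad |z-\bar z|+|v-\bar v|\le\eta&\quad&\text{for }t\le0,\label{B3}\\
&\sigma\ge\sigma_0-1,\quad |y_+|\le3\eta,\quad|y_-|\le5\eta,\quad|\omega-\Omega|\le\lambda\eta&&\text{for }t>0.\label{B4}
\end{alignat}
\end{defi}

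By Lemma \ref{ref}, $\Lambda(-T)=J(\sigma_0)+O(\e_0^{100})$. So $\sigma(-T)=\sigma_0+o(1)$, and these inequalities are strict at time $-T$.

\begin{prop}\label{finite}
For $\beta$ small and any $T\ge1$, there is a point of $\mathcal P$ such that $|v^\infty|=\beta$ and the solution is trapped on $[-T,T]$.
\end{prop}

This rests on the following statement, whose proof we postpone to the next subsection.

\begin{prop}\label{boot}
Assume that the solution is trapped on $[-T,t^*]$. Then the inequalities \eqref{B1}--\eqref{B4} are strict on this interval, except possibly those on $b_+$ and $y_+$. If $t^*\ge0$, then \eqref{B4} holds strictly at $t=0$, and $y_+(0)=(s_1+o(1))\eta(0)$. Moreover,
\begin{equation}\label{trans}
\Big(\frac{b_+}{\e^{1/4}W}\Big)'=e_0\frac{b_+}{\e^{1/4}W}+o(1),\qquad
\Big(\frac{y_+}\eta\Big)'=\lambda\Big(\frac{y_+}\eta+o(1)\Big),
\end{equation}
the second identity being for $t\ge0$. Finally,
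\begin{alignat}{2}
&\|(w,\partial_tw)\|_{H^1\times L^2}\lesssim\e_0^{100}e^{\kappa t/2}&\quad&\text{for }t\le0,\label{past}\\
&\|(w,\partial_tw)\|_{H^1\times L^2}\lesssim\e_0,\qquad \e^{-1}\lesssim\e_0^{-1}+\log(T_0+t)&&\text{for }t\ge0.\label{future}
\end{alignat}
\end{prop}

\begin{proof}[Proof of Proposition \ref{finite}]
Let $T^*$ be the first time in $[-T,T]$ at which
\[
|b_+|\ge\e^{1/4}W,\qquad\text{or}\qquad t\ge0\ \text{ and }\ |y_+|\ge\eta .
\]
Put $T^*=T$ if there is no such time. By Proposition \ref{boot} and continuity, the solution exists and is trapped on $[-T,T^*]$. By \eqref{trans}, an exit inequality which holds at $T^*$ is strict immediately afterwards. Together with continuous dependence on the data, this shows that $T^*$ is continuous on $\mathcal P$. So the sets
\begin{align*}
\mathcal A_\pm&=\{\pm b_+\ge\e^{1/4}W\text{ at time }T^*\},\\
\mathcal B_\pm&=\{T^*\ge0\text{ and }\pm y_+\ge\eta\text{ at time }T^*\}\cup\{s_1=\pm2\}
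\end{align*}
are closed.

We have $\{s_2=\pm2\}\subset\mathcal A_\pm$ and $\mathcal A_+\cap\mathcal A_-=\emptyset$. If $s_1=\pm2$ and $T^*\ge0$, then $T^*=0$ and $\pm y_+(0)>0$. Hence $\mathcal B_+\cap\mathcal B_-=\emptyset$. Consider the three continuous functions
\[
|v^\infty|-\beta,\qquad \operatorname{dist}(\cdot,\mathcal B_-)-\operatorname{dist}(\cdot,\mathcal B_+),\qquad \operatorname{dist}(\cdot,\mathcal A_-)-\operatorname{dist}(\cdot,\mathcal A_+).
\]
Each takes opposite signs on the corresponding pair of opposite faces of $\mathcal P$. For the first one this follows from Lemma \ref{ref} and $\rho\Omega(\rho)\sim\sqrt{c_*}\,\e(\rho)$. By the Poincar\'e-Miranda theorem they have a common zero. This point lies in none of the four sets, so $T^*=T$ there.
\end{proof}

\subsection{Bootstrap estimates}

\begin{proof}[Proof of Proposition \ref{boot}]
\textbf{Step 1. The equations.} By \eqref{B3}, \eqref{B4} and Lemma \ref{ref}, we have $\delta(z,v)\lesssim\e$. We claim that
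\begin{equation}\label{Ebound}
|\E|+|\nabla\E|\lesssim\e We^{-d/4}.
\end{equation}
For $t\le0$, Lemma \ref{ref} and $\E\in S^A$ give the factor $\e_0^Ae^{\kappa(t+t_1)}$, which is $O(\e W)$ by the choice of $A$. For $t>0$ we have $|v-\Omega(\rho)z^\perp|\le\eta$. So Proposition \ref{slow}(ii) and the mean value theorem in $v$ give the factor $\tau^{-1}+\e^{A-1}\eta$, which is again $O(\e W)$.

By \eqref{fb}, $\partial_tV=X\U+m\cdot\partial_v\U$. Hence
\[
(\partial_t^2-\Delta+1)V-V^3=\E+\M,\qquad \M=m\cdot\partial_v(X\U)+\partial_t(m\cdot\partial_v\U).
\]
For $\Theta\in\{\Phi_1,\Phi_2,\Psi\}$ we have $\partial_t\Theta=v\cdot\partial_z\Theta$, and direct computation gives
\begin{align*}
\jp{w,\Theta}'&=\Pi[\Theta]+2\jp{w,\partial_t\Theta}-\jp{m\cdot\partial_v\U,\Theta},\\
\Pi[\Theta]'&=\jp{3Vw^2+w^3-\E-m\cdot\partial_v(X\U),\Theta}+\jp{m\cdot\partial_v\U,\partial_t\Theta}\\
&\quad-\jp{w,(\partial_t^2-\Delta+1-3V^2)\Theta}.
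\end{align*}
The last operator maps $\Phi_i$ to $O(\e e^{-d/4})$, and $\Psi$ to $-e_0^2\Psi+O(\e e^{-d/4})$. Also $\jp{\Phi,\Psi}=O(\e)$. With \eqref{Tfacts}, \eqref{B1}, \eqref{B2} and \eqref{Ebound}, we obtain
\begin{equation}\label{modes}
a'=\tilde a+O(\e W),\qquad \tilde a'=-a-2\tilde a+O(\e W),\qquad b_\pm'=\pm e_0b_\pm+O(\e W).
\end{equation}
In particular,
\begin{equation}\label{Mbound}
|m|+|m'|\lesssim\e^{1/4}W,\qquad |\M|+|\nabla\M|\lesssim\e^{1/4}We^{-d/4}.
\end{equation}

For $t<-T$, we freeze $z$, $\e$ and $W$ at their values at $-T$, and set
\[
w(t)=(t+T)\chi(2(t+T))\,\partial_tw(-T).
\]
This extension is $C^1$ in time, vanishes for $t\le-T-1$, and satisfies \eqref{B1}. Then $w=\G\N$, where $\N=3V^2w+3Vw^2+w^3-\E-\M$ for $t\ge-T$. At all times,
\begin{equation}\label{Ndec}
\N=3\sum_jQ(\cdot-z_j)^2w+w^3+\N_1,\qquad |\N_1|\lesssim\e^{1/4}We^{-d/8}.
\end{equation}

\smallskip
\textbf{Step 2. Drift of the radius.} The operator $D$ is skew-adjoint and commutes with $\Delta$. So $\jp{\Delta V-V+V^3,DV}=0$, and
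\[
\jp{(\Delta-1+3V^2)w,DV}=\jp{w,D(\Delta V-V+V^3)}.
\]
It follows that
\[
\Lambda'=\jp{w,D(\E+\M)}-\jp{3Vw^2+w^3,DV}=O(|z|W^2).
\]
The point is that this is quadratic in $W$. Since $|J'(\sigma)|\gtrsim\e$, we get $|\sigma'|\lesssim|z|W^2/\e$. At all times this gives $W'=o(W)$ and $\e'=o(\e)$. With \eqref{modes}, it improves the bounds on $a,\tilde a,b_-$ in \eqref{B2} and proves the first identity in \eqref{trans}.

Let $t\ge0$. Then
\[
|\sigma'|+|(\log\tau)'|\le\eta^2\le2(T_0+t)^{-11/10}+2\tau^{-11/10}.
\]
Thus $\log\tau-\log(T_0+t)$ is nonincreasing whenever it is positive. This proves the bound on $\e^{-1}$ in \eqref{future}. Consequently,
\begin{equation}\label{eta}
\eta\le\e^{500},\qquad |\eta'|\lesssim\eta^{1+1/p}\qquad(t\ge0).
\end{equation}
Define $t_0(t)=t-c\,\eta(t)^{-1/p}$ for $t>0$, with $c$ a small constant, and $t_0(t)=-\infty$ for $t\le0$. Since $1/p<2$, the quantities $\eta$ and $\e$ vary by bounded factors on $[t_0(t),t]\cap[0,\infty)$. Therefore
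\begin{equation}\label{window}
W(s)\lesssim W(t)\qquad\text{for }t_0(t)\le s\le t .
\end{equation}

We also record a weak bound on $\partial_tw$. Let $h$ satisfy $|h|+|\Delta h|\lesssim e^{-d(t)/4}$. On $[t-1,t]$, the function $s\mapsto\jp{w(s),h}$ and its second derivative are $O(W(t))$, by \eqref{Ndec}. Taylor's formula gives
\begin{equation}\label{weak}
|\jp{\partial_tw(t),h}|\lesssim W(t).
\end{equation}
In particular,
\begin{equation}\label{LJ}
J(\sigma)=\Lambda=\J(z,v)+O(|z|W).
\end{equation}

\smallskip
\textbf{Step 3. Global bounds.} We extend all functions by $0$ after $t^*$ when computing fluxes. Since $|v|\le1/2$, the maps $y\mapsto y-z_j(\phi(y))$ are uniformly bi-Lipschitz when $\phi$ is $1$-Lipschitz. Hence $[e^{-d/9}]\lesssim1$.

If $\phi$ takes values in $[-T,t^*]$, local conservation of energy gives
\[
E(u,\partial_tu)=\int\Big(\frac{|\partial_tu|^2+|\nabla u|^2+u^2}2-\frac{u^4}4+\partial_tu\,\nabla u\cdot\nabla\phi\Big)(\phi(y),y)\,dy .
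\]
The integrand is at least $u^2/2-u^4/4\ge w^2/8-CV^2$, because $w$ is uniformly small. The energy is $O(1)$. Truncating a general $\phi$ to $[-T,t^*]$, and also using constant $\phi$, we get
\begin{equation}\label{wflux}
[w^2]\lesssim1,\qquad \|(w,\partial_tw)\|_{H^1\times L^2}\lesssim1 .
\end{equation}

At all times $W|z|^{10}\le\e_0$. So \eqref{Ndec} and \eqref{B1} give
\begin{equation}\label{Nfar}
|\N(s,y)|\lesssim\jp y^{-1/4}\big(\e_0\jp y^{-9}+\sigma_0^{-1}w^2\big).
\end{equation}
In the backward cone of $(t,x)$ we have $\jp y^{-1/4}\lesssim\jp x^{-1/4}\jp{t-s}^{1/4}$. Use Lemma \ref{flux} for $t-s\ge M$ and \eqref{short} for $t-s\le M$. This yields
\[
\jp x^{1/4}|w|\lesssim C_M\e_0+\sigma_0^{-1}\big(M^{-1/4}+C_M\sigma_0^{-2}\big).
\]
Taking $M$ large and then $\beta$ small improves the second bound in \eqref{B1}.

Multiplying the two bounds in \eqref{B1} gives $\|w\|_{L^\infty}^2\lesssim|z|W$. Hence $\|\N\|_{L^2}\lesssim|z|W$, and the linear energy estimate proves \eqref{past}.

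\smallskip
\textbf{Step 4. Local decay.} We now improve the first bound in \eqref{B1}. Fix $t$, write $W=W(t)$ and $Q_j=Q(\cdot-z_j(t))$, and fix $M\ge1$. In this step $o(1)$ may depend on $M$, but the implicit constants do not. We claim that for $t'\in[t-2M,t]$ and $M_1\in[M,3M]$,
\begin{equation}\label{recent}
w(t')=3\sum_j\G\big(\mathbf 1_{[t'-M_1,t']}Q_j^2w\big)(t')+O\big((M^{-1/4}+o(1))W\jp d^{1/4}\big).
\end{equation}
To see this, split the time integral in $w=\G\N$ into three parts.

The times $s\le t_0(t)$ only matter if $t>0$. Lemma \ref{old} applies, by \eqref{wflux} and \eqref{Nfar}. It bounds their contribution by $C\eta^{12/11}\jp x^{1/4}$. This is $o(W\jp d^{1/4})$ by \eqref{eta}, since $\jp x\lesssim\sigma\jp d$.

For $t_0(t)\le s\le t'-M_1$, \eqref{Ndec} and \eqref{window} give $|\N|\lesssim W\jp d^{1/4}(e^{-d/8}+w^2)$. In the backward cone, $\jp{d(s,y)}\lesssim(t'-s)\jp{d(t',x)}$. Lemma \ref{flux} with $\gamma=1/4$ gives the term $M^{-1/4}W\jp d^{1/4}$.

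For $s\ge t'-M_1$, use \eqref{short} and finite speed of propagation. The terms $w^3$ and $\N_1$, and the replacement of $z_j(s)$ by $z_j(t)$, contribute $o(W\jp d^{1/4})$. This proves \eqref{recent}.

Translate the space variable so that the centre $z(t)$ is at the origin. On $[t-3M,t]$ put
\[
\psi=3\G(\mathbf 1_{[t-3M,t]}Q^2w),\qquad h=w-\psi .
\]
By Lemma \ref{flux} and \eqref{short}, $|\psi|\lesssim W$, so $|h|\lesssim W\jp x^{1/4}$. The terms in \eqref{recent} coming from the other solitons are $O(C_MWe^{-|x-z_j|})$, and $|z_j|\to\infty$ in the new coordinates. Hence, with $\vartheta=M^{-1/4}+o(1)$,
\begin{equation}\label{hsmall}
|h|\lesssim\vartheta W\jp x^{1/4}\qquad\text{on }[t-2M,t].
\end{equation}

Now $\partial_t^2\psi+L\psi=3Q^2h$, with zero data at time $t-3M$. By \eqref{KK}, for $t'\in[t-M,t]$,
\[
\|\jp x^{-3}P_c\psi(t')\|_{H^1}\lesssim(\vartheta+M^{-1/2})W\lesssim\vartheta W .
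\]
By symmetry, \eqref{B2} bounds the pairings of $w(t')$ with $Y$ and $\nabla Q$ centred at $z(t')$, and $z(t')-z(t)=o(1)$. With \eqref{hsmall}, the pairings of $\psi=w-h$ with $Y$ and $\nabla Q$ are $O(\vartheta W)$. Therefore
\[
\|Q^2\psi\|_{H^1}+\|Q^2h\|_{L^\infty}\lesssim\vartheta W\qquad\text{on }[t-M,t].
\]

The same holds around each soliton. Apply \eqref{recent} at $t'=t$, with some $M'\le M$ in place of $M$ and $M_1$, and then use \eqref{short}. We obtain
\[
|w(t)|\lesssim\big(M'^{-1/4}+C_{M'}M^{-1/4}+o(1)\big)W\jp d^{1/4}.
\]
Choose $M'$ large, then $M$ large, then $\beta$ small. This gives $|w|\le\frac12W\jp d^{1/4}$.

\smallskip
\textbf{Step 5. Motion of the centres.} For $t\le0$, let $\mathfrak d=|z-\bar z|+|v-\bar v|/\lambda_0$. By \eqref{kappa}, $\mathfrak d'\le\frac\kappa2\mathfrak d+|m|/\lambda_0$. Since $\mathfrak d(-T)=0$ and $W\approx\e_0^{10}\eta_0e^{\kappa t}$,
\[
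\mathfrak d\lesssim W/\lambda_0^2\le\e_0^7\eta .
\]
By \eqref{LJ} and Lemma \ref{ref}, $J(\sigma)=J(\sigma_0)+O(\e_0^{100})$. So \eqref{B3} is strict.

At $t=0$, \eqref{refdata} and \eqref{LJ} give $|\sigma-\sigma_0|\le\e_0^5\eta$. Therefore
\[
y_+=(s_1+o(1))\eta,\qquad y_-=(4+o(1))\eta,\qquad \omega-\Omega=o(\lambda\eta),
\]
the last estimate by Lemma \ref{lin}.

For $t\ge0$, apply Lemma \ref{lin} with $\zeta=O(\sigma W)$. The quantities $\zeta$ and $m$ are $o(\lambda^2\eta)$, and $\sigma'=O(\eta^2)$. We obtain $\omega-\Omega=o(\lambda\eta)$ and
\[
y_\pm'=\pm\lambda y_\pm+o(\lambda\eta).
\]
Also $\eta'=o(\lambda\eta)$ by \eqref{eta}. This improves the bounds on $\omega$ and $y_-$, and proves the second identity in \eqref{trans}.

\smallskip
\textbf{Step 6. The energy barrier.} It remains to show that the ring does not contract. Expand the energy around $V$. By \eqref{B1} and \eqref{weak}, all terms that contain both $V$ and $w$ are $O(W)$, and $\int w^4=o(\|w\|_{L^2}^2)$. Thus
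\[
E(u,\partial_tu)=E(V,\partial_tV)+\big(\tfrac12+o(1)\big)\|(w,\partial_tw)\|_{H^1\times L^2}^2+O(W).
\]
Let $t\ge0$. By \eqref{ER} and $V-R_z\in T^2$, we have $E(V,0)=NE(Q,0)+o(\e^2)$. Also
\[
\|\partial_tV\|_{L^2}^2=(\mu+o(1))|v|^2=(\mu c_*+o(1))\e^2 .
\]
Compare the energy at times $t$ and $0$, using \eqref{past} at $t=0$. This gives
\[
(\mu c_*+o(1))\e^2+(1+o(1))\|(w,\partial_tw)\|_{H^1\times L^2}^2=(\mu c_*+o(1))\e_0^2 .
\]
Hence $\sigma\ge\sigma_0-o(1)$, and the first bound in \eqref{future} holds. The proof is complete.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

Fix $\beta$ small. For $n\ge1$, let $u_n$ be the solution given by Proposition \ref{finite} with $T=n$, and let $(z^n,v^n)$ be the corresponding solution of \eqref{fb}. Along a subsequence, the parameters converge in $\mathcal P$. Let $(\bar z,\bar v)$ be the trajectory of Lemma \ref{ref} for the limit parameters, and let $z^\infty,v^\infty$ be its asymptotic data. By continuity, $|v^\infty|=\beta$. Note that $\e_0\approx\beta$.

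By \eqref{B3}, \eqref{B4}, \eqref{future} and \eqref{fb}, the functions $(z^n,v^n)$ are bounded in $C^1$ on compact intervals. After extraction they converge locally uniformly to some $(z,v)$ with $z'=v$.

The sequence $(u_n,\partial_tu_n)$ is bounded in $H^1\times L^2$, and $u_n$ is bounded in $L^\infty$, uniformly in time. After a further extraction, $u_n$ converges in $C_{\rm loc}(\R,L^2_{\rm loc})$ to a distributional solution $u$ of \eqref{NLKG}. Moreover $(u_n,\partial_tu_n)(t)\rightharpoonup(u,\partial_tu)(t)$ in $H^1\times L^2$ for every $t$. Since $u^3\in L^\infty(\R,L^2)$, we have $(u,\partial_tu)\in C(\R,H^1\times L^2)$.

For $t\le0$, the bounds \eqref{past}, \eqref{Mbound} and \eqref{B3} pass to the limit:
\[
\big\|(u,\partial_tu)(t)-(\U,X\U)(\bar z(t),\bar v(t))\big\|_{H^1\times L^2}\lesssim e^{\kappa t/2}.
\]
We have $\U-B\in S^2$ and $F\in S^2$, and $\e(|\bar z(t)|)$ decays exponentially. So (i) follows from Lemma \ref{ref}.

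For $t\ge0$, we have $\|V-R_z\|_{H^1}+\|\partial_tV\|_{L^2}\lesssim\e\lesssim\beta$ for each $n$. With \eqref{future} and weak lower semicontinuity, this gives (ii).

Finally, \eqref{B4} gives $\rho=\sigma+o(1)$ and $\theta'=(1+o(1))\Omega(\sigma)$ for each $n$. With \eqref{future}, in the limit,
\[
\beta^{-1}\lesssim e^{\ell(t)/2}\lesssim\beta^{-1}+\log(2+t),\qquad \theta'(t)\approx\frac{e^{-\ell(t)/2}}{\ell(t)}\qquad(t\ge0).
\]
This yields (iii), the last two bounds holding for $t\ge e^{1/\beta}$. Theorem \ref{main} is proved. \qed

\end{document}
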